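\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\advance\textwidth by 50pt
\advance\oddsidemargin by -25pt
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}{Definition}[section]
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\setlist[enumerate]{label=(\textit{\roman*})}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\tp}{\widetilde\psi}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\begin{center}
{\Large\bf The Semi-Geostrophic System as a Global-in-Time Limit\\[1mm] of the Navier-Stokes Equations}

\vspace{3mm}
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
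We prove that solutions of the rotating, stratified Navier-Stokes equations in the Boussinesq approximation converge, along subsequences and on every time interval, to stable weak solutions of the two-dimensional periodic semi-geostrophic system. The limiting initial state is an arbitrary convex geopotential and may contain fronts. The flows are invariant along a nearly horizontal direction, the data are balanced, the Prandtl number is one, and the viscosity vanishes slowly compared with the slope of that direction. No regularity of the limit is assumed, and its convexity is part of the conclusion. The proof rests on two further results: the viscous semi-geostrophic system has global smooth convex solutions for large data, and their energy dissipation vanishes with the viscosity.
\end{abstract}

{\em Keywords:} geophysical fluid mechanics, fronts, singular limits, Monge-Amp\`ere equation.

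\smallskip
{\em MSC classification:} 35Q35, 35Q86, 35J96, 76U60

\section{Introduction}

Weather fronts form in a rotating, stratified fluid whose motion obeys the Navier-Stokes equations. Most of the theory of fronts, however, is built on a reduced model, the semi-geostrophic system \cite{HB,hoskins}. Cullen and Purser \cite{CP} showed how to continue its solutions when they are discontinuous, by requiring a modified geopotential to be convex at each time. This stability principle underlies the existence theory. It is imposed on the reduced model, and one would like to know whether the Navier-Stokes dynamics actually produces these discontinuous convex solutions.

In this paper we prove that it does, for all time and for every convex initial state, in a periodic slice geometry.

In \cite{BB}, Benamou and Brenier used optimal transport to construct global weak solutions in dual variables. Measure-valued data were treated in \cite{loeper,AG}, and the compressible system in \cite{CM}. In \cite{CF}, Cullen and Feldman obtained Lagrangian solutions in physical space; see \cite{FT} for general data and \cite{ACDF,ACDF3} for Eulerian solutions. In \cite{CGP}, Cullen, Gilbert and Pelloni constructed Lagrangian solutions of the compressible system. Their stated motivation, which is also our starting point, was the difficulty of relating dual solutions to the Navier-Stokes equations. These constructions, like the entropic one in \cite{CMal}, approximate the solution by schemes that have the stability principle built in.

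The result closest to ours is due to Brenier and Cullen \cite{BC}. They derived the semi-geostrophic equations in a vertical slice from the Navier-Stokes-Boussinesq equations, on any time interval on which the limit is smooth and uniformly convex. This excludes fronts. Brenier \cite{brenier} also justified the limit of zero inertia at fixed friction or viscosity, which leads to models of Darcy or Stokes type. In the presence of fronts the evidence has been numerical \cite{VCC,egan}, and simulations with diffusion show that the potential vorticity generated at a front can alter the subsequent flow \cite{NH}. We know of no earlier derivation that reaches discontinuous solutions.

\smallskip
Our argument passes through the semi-geostrophic system with diffusion. When momentum and heat diffuse at the same rate, the potential vorticity of this system obeys a minimum principle, so convexity is propagated. Two difficulties remain. The first is global regularity: the velocity solves a linearised Monge-Amp\`ere equation whose ellipticity is not controlled. The second is that a front might dissipate a finite amount of energy as the diffusion tends to zero, as a shock does. The limit would then solve a different equation.

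We resolve both with one estimate. The stream function has a logarithmic modulus of continuity which depends only on a \emph{lower} bound for the potential vorticity, and which therefore holds uniformly across fronts. The H\"older estimates of \cite{CG,le,cui} need an upper bound as well. This is not available here, because diffusion produces potential vorticity.

Several tools come from elsewhere. The partial Legendre transform was applied to the linearised Monge-Amp\`ere equation, under two-sided bounds, by Wang \cite{wang}; see also \cite{WZ}. We combine it with the Courant-Lebesgue lemma and with Bernstein's planar $L^2$ identity. A divergence-free drift is treated as an antisymmetric diffusion, as in \cite{osada}. The dissipation is estimated through a mollified energy balance in the spirit of \cite{CET} and a doubling of variables in the spirit of \cite{kruzhkov}. The final comparison adapts the relative entropy of \cite{BC}.

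The paper is organised as follows. Section \ref{s:not} fixes notation. Section \ref{s:form} formulates the equations and lists the known results that we use. The theorems are stated in Section \ref{s:main}. Section \ref{s:stream} contains the estimates for the stream function. From these we deduce global regularity in Section \ref{s:reg} and the bound on the dissipation in Section \ref{s:diss}. The convergence theorem is proved in Section \ref{s:conv}.

\section{Conventions, notation and definitions}\label{s:not}

\begin{itemize}
\item $\T^2=\R^2/\mathbb Z^2$, and functions on $\T^2$ are identified with periodic functions on $\R^2$. Integrals are over $\T^2$ unless otherwise indicated, and $\|\cdot\|_m$ is the norm of $L^m(\T^2)$.
\item $J(a_1,a_2)=(-a_2,a_1)$, and $F\#\mu$ is the push forward of a measure $\mu$ by a map $F$.
\item To a periodic function $p$ we associate $P(x)=\frac12|x|^2+p(x)$ and its Legendre transform $P^*$. If $p$ is smooth, we write
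\[
A=D^2P=I+D^2p,\qquad q=\det A,\qquad \lambda=\tr A .
\]
The quantity $q$ is the \emph{potential vorticity}.
\item $\hat A=J^TAJ$ is the cofactor matrix of $A$. Its rows are divergence free, so that
\[
Lg:=\nabla\cdot(\hat A\nabla g)=\hat A:D^2g .
\]
\item $C$ denotes an absolute constant, which may change from line to line, unless a dependence is stated.
\end{itemize}

\begin{definition}
The set $\K$ of \emph{stable states} consists of the periodic functions $p$ of mean zero for which $P$ is convex. The \emph{potential density} of $p\in\K$ is the probability measure $\nu=\nabla P\#dx$ on $\T^2$.
\end{definition}

For $p\in\K$, the inequality $P(x\pm e_i)\ge P(x)\pm\pa_iP(x)$ bounds the gradient, and $\pa_i^2p\ge-1$ has mean zero. Hence
\begin{equation}\label{basic}
|\pa_ip|\le\tfrac12,\qquad \int|\pa_i^2p|\le2,\qquad \int|\Delta p|\le 4,\qquad \int\lambda=2,
\end{equation}
where second derivatives are understood as measures. In particular $\|\nabla(p-p')\|_2^2\le8\|p-p'\|_\infty$ for $p,p'\in\K$. Thus $\K$ is compact in the uniform topology, which coincides on $\K$ with that of $H^1$.

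\section{The equations: formulation and existing results}\label{s:form}

\subsection{The Navier-Stokes equations in a tilted slice}

We normalise the Coriolis parameter and the background buoyancy frequency to $1$, and take the viscosity and the thermal diffusivity both equal to $\mu$. The velocity $V$, buoyancy perturbation $b$ and pressure $\varpi$ are functions of time $s$ and position $r\in\R^3$, and satisfy
\begin{equation}\label{3d}
\begin{aligned}
&\pa_sV+V\cdot\nabla V+e_3\times V+\nabla\varpi=b\,e_3+\mu\Delta V,\qquad\nabla\cdot V=0,\\
&\pa_sb+V\cdot\nabla b+V_3=\mu\Delta b .
\end{aligned}
\end{equation}
Fix a small angle $\alpha>0$ and the orthonormal frame
\[
a_1=(1,0,0),\qquad a_2=(0,\sin\alpha,\cos\alpha),\qquad d=(0,\cos\alpha,-\sin\alpha).
\]
We consider flows that are invariant in the direction $d$ and periodic in $x=(r\cdot a_1,r\cdot a_2)$. Put
\[
\begin{gathered}
V=\sin\alpha\,(u_1a_1+u_2a_2)+\cos\alpha\,\theta_1d,\qquad b=\cos\alpha\,\theta_2,\qquad\varpi=\cos^2\!\alpha\;\pi,\\
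t=s\sin\alpha,\qquad\mu=\kappa\sin\alpha,\qquad\eps=\tan\alpha .
\end{gathered}
\]
For $V=U_1a_1+U_2a_2+vd$ one has $V_3=U_2\cos\alpha-v\sin\alpha$ and
\[
e_3\times V=-(U_2\sin\alpha+v\cos\alpha)a_1+U_1\sin\alpha\,a_2+U_1\cos\alpha\,d .
\]
Since $e_3=\cos\alpha\,a_2-\sin\alpha\,d$, the system \eqref{3d} becomes, without approximation,
\begin{align}
&\pa_t\theta+u\cdot\nabla\theta+u=J\theta+\kappa\Delta\theta,\label{ns1}\\
&\eps^2(\pa_tu+u\cdot\nabla u+Ju-\kappa\Delta u)+\nabla\pi=\theta,\qquad\nabla\cdot u=0,\label{ns2}
\end{align}
on $\T^2$. The two components of $\theta$ are the along-front wind and the buoyancy. They are of order one, while the cross-front wind is of order $\eps$. This is the frontal scaling of \cite{HB}.

By the two-dimensional Navier-Stokes theory, smooth data give a unique global smooth solution of \eqref{ns1}-\eqref{ns2}. It satisfies
\begin{equation}\label{nsenergy}
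\frac12\frac d{dt}\big(\|\theta\|_2^2+\eps^2\|u\|_2^2\big)+\kappa\big(\|\nabla\theta\|_2^2+\eps^2\|\nabla u\|_2^2\big)=0 .
\end{equation}

\subsection{The semi-geostrophic equations}

Setting $\eps=0$ gives $\theta=\nabla p$, and we obtain the \emph{viscous semi-geostrophic system}
\begin{equation}\label{vsg}
\pa_t\nabla p+Au=J\nabla p+\kappa\Delta\nabla p,\qquad\nabla\cdot u=0 .
\end{equation}
Here $Au=u\cdot\nabla(\nabla P)$. For $\kappa=0$ this is the periodic semi-geostrophic system studied in \cite{loeper,ACDF}.

Integrating \eqref{vsg} over $\T^2$ shows that $u$ has mean zero. Thus $u=J\nabla\psi$ with $\psi$ periodic, and taking the curl of \eqref{vsg} gives
\begin{equation}\label{ell}
L\psi=\Delta p,\qquad\int\psi=0 .
\end{equation}
Since $u$ is divergence free, smooth solutions of \eqref{vsg} satisfy
\begin{align}
&\frac12\frac d{dt}\|\nabla p\|_2^2+\kappa\|D^2p\|_2^2=0,\label{venergy}\\
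&\frac d{dt}\int\varphi(\nabla P)\,dx=\int\nabla\varphi(\nabla P)\cdot J\nabla p\,dx-\kappa\int\tr\big(D^2\varphi(\nabla P)A^2\big)\,dx\label{vweak}
\end{align}
for all $\varphi\in C^\infty(\T^2)$.

\begin{definition}\label{weak}
A \emph{stable weak solution} of the semi-geostrophic system is a curve $p\in C([0,\infty);\K)$ such that, for all $\varphi\in C^\infty(\T^2)$ and $t>0$,
\[
\int\varphi(\nabla P_t)\,dx-\int\varphi(\nabla P_0)\,dx=\int_0^t\!\!\int\nabla\varphi(\nabla P_s)\cdot J\nabla p_s\,dx\,ds .
\]
\end{definition}

This is the notion used in \cite{loeper,AG}. If the potential densities $\nu_t$ are absolutely continuous, it is the dual formulation of \cite{BB}:
\begin{equation}\label{dual}
\pa_t\nu+\nabla\cdot(\nu w)=0,\qquad w(t,y)=J\big(y-\nabla P_t^*(y)\big).
\end{equation}

\subsection{Existing results}

We use two theorems on transport.

\begin{theorem}[\cite{cordero}; see also \cite{ACDF}]\label{t:ot}
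An element of $\K$ is uniquely determined by its potential density.
\end{theorem}

\begin{theorem}[\cite{ambrosio}]\label{t:amb}
Let $w\in L^\infty((0,T)\times\T^2)\cap L^1(0,T;BV(\T^2))$ be divergence free. Then $w$ has a unique regular Lagrangian flow $\Phi_t$, and $\Phi_t$ preserves Lebesgue measure and is a.e.\ invertible. Every bounded, weakly continuous solution of $\pa_t\nu+\nabla\cdot(\nu w)=0$ satisfies $\nu_t=\Phi_t\#\nu_0$.
\end{theorem}

We also use standard estimates for the heat equation on $\T^2$ \cite{LSU}. For $1<m<\infty$ and $0<\beta<1$,
\begin{gather}
\Big\|\nabla\int_0^te^{\kappa(t-s)\Delta}\nabla\cdot F(s)\,ds\Big\|_{L^m((0,T)\times\T^2)}\le\frac{C_m}\kappa\|F\|_{L^m((0,T)\times\T^2)},\label{maxreg}\\
\|e^{\tau\Delta}g\|_{C^{1,1/4}}\le C(1+\tau^{-3/4})\|g\|_8,\label{heat1}\\
\|e^{\tau\Delta}g\|_{C^{k+2,\beta/2}}\le C_{k,\beta}(1+\tau^{-1+\beta/4})\|g\|_{C^{k,\beta}} .\label{heat2}
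\end{gather}
Finally we need the Schauder estimates \cite[Chapter 6]{GT} with polynomial constants. If $R\ge2$, $a\ge R^{-1}I$ and $\|a\|_{C^{k,\beta}}\le R$, then
\begin{equation}\label{schauder}
\|g\|_{C^{k+2,\beta}}\le R^{N}\big(\|a:D^2g\|_{C^{k,\beta}}+\|g\|_\infty\big),\qquad N=N(k,\beta).
\end{equation}
To see this, normalise $a(x_0)$ to $I$ by a linear change of variables, and rescale a ball whose radius is a large negative power of $R$ to unit size. The coefficients are then close to $I$ in $C^{k,\beta}$, and the usual interior estimate applies with a constant depending only on $k$ and $\beta$. Undoing the two changes costs a power of $R$.

\section{Statement of the main results}\label{s:main}

Let $\eps_n,\kappa_n\to0$ be positive numbers such that
\begin{equation}\label{regime}
\kappa_n^3\,\log\log(1/\eps_n)\to\infty .
\end{equation}

\begin{definition}\label{balanced}
Smooth data $(\theta_0^n,u_0^n)$ with $\nabla\cdot u_0^n=0$ are a \emph{balanced approximation} of $p_0\in\K$ if there are smooth $p_0^n\in\K$, numbers $c_n\in(0,1]$ and constants $M>0$, $\gamma\in(0,1]$ such that
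\begin{gather}
p_0^n\to p_0\ \text{ uniformly},\qquad\|p_0^n\|_{C^5}\le M\exp(\kappa_n^{-3}),\label{d1}\\
\det(I+D^2p_0^n)\ge c_n,\qquad c_n^2\log(1/\kappa_n)\to\infty,\label{d2}\\
\|\theta_0^n-\nabla p_0^n\|_2+\eps_n\|u_0^n\|_2\le M\eps_n^\gamma .\label{d3}
\end{gather}
\end{definition}

\begin{remark}\label{r:data}
Every $p_0\in\K$ has such an approximation. Let $\rho_\kappa$ be a standard mollifier at scale $\kappa$, and for large $n$ take
\[
c_n=(\log(1/\kappa_n))^{-1/4},\qquad p_0^n=(1-\sqrt{c_n})\,\rho_{\kappa_n}*p_0,\qquad\theta_0^n=\nabla p_0^n,\qquad u_0^n=0 .
\]
If $\nu_0\le1/c$, one can take $c_n=c$ and $p_0^n=\rho_{\kappa_n}*p_0$. Indeed, the absolutely continuous part of $D^2P_0$ then has determinant at least $c$ a.e.\ \cite{mccann}, and $\sqrt{\det}$ is concave and increasing on nonnegative matrices. If $p_0$ is smooth and $D^2P_0>0$, the data may be taken independent of $n$.
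\end{remark}

\begin{theorem}\label{main}
Assume \eqref{regime}, and let $p_0\in\K$. Let $(\theta_n,u_n)$ solve \eqref{ns1}-\eqref{ns2} with parameters $\eps_n,\kappa_n$, and with data that form a balanced approximation of $p_0$. Then every subsequence has a further subsequence along which the following hold, for some stable weak solution $p$ with initial value $p_0$ and for every $T>0$.
\begin{enumerate}
\item $\theta_n\to\nabla p$ and $\eps_nu_n\to0$ strongly in $C([0,T];L^2(\T^2))$.
\item The limit conserves energy, $\|\nabla p_t\|_2=\|\nabla p_0\|_2$, and the dissipation vanishes:
\[
\kappa_n\int_0^T\big(\|\nabla\theta_n\|_2^2+\eps_n^2\|\nabla u_n\|_2^2\big)\,dt\to0 .
\]
\item If $\inf_nc_n>0$, then $\nu_t$ is bounded and is a rearrangement of $\nu_0$. Moreover the limit is Lagrangian in physical space: there are measure-preserving maps $F_t$ of $\T^2$, with $F_0=\mathrm{id}$, such that $Z_t=\nabla P_t\circ F_t$ solves $\pa_tZ=J(Z-F)$ in the sense of distributions.
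\end{enumerate}
\end{theorem}

\begin{remark}
The limit can be discontinuous, even in case (\emph{iii}). Suppose that $\nu_0$ is bounded and vanishes on a disc of radius $r$. Since $|w|\le1/\sqrt2$, the density $\nu_t$ vanishes on a disc for $t<\sqrt2\,r$. A continuous $\nabla P_t$ would be onto, and $\nu_t$ would have full support. So $\nabla P_t$ is discontinuous for all these $t$.
\end{remark}

The main work lies in the following result on the viscous system.

\begin{theorem}\label{viscous}
Let $0<\kappa\le\frac14$ and $0<c\le1$, and let $p_0\in\K$ be smooth with $\det(I+D^2p_0)\ge c$. Then \eqref{vsg} has a unique smooth solution on $[0,\infty)\times\T^2$ with initial value $p_0$, $\int p=0$ and $A>0$. It has the following properties.
\begin{enumerate}
\item $q\ge c$ everywhere.
\item Put $\Lambda=\exp((c\kappa)^{-2})+\|p_0\|_{C^5}$. For each $T$ there is $C_T$, depending only on $T$, such that on $[0,T]$
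\[
\|p\|_{C^4}+\|A^{-1}\|_\infty+\|\pa_tp\|_{C^2}+\|u\|_{C^3}+\|\pa_tu\|_2\le\Lambda^{C_T}.
\]
\item For each $T$,
\[
\kappa\int_0^T\|D^2p\|_2^2\,dt\le\frac{C(1+T)}{\big(c^2\log(1/\kappa)\big)^{1/4}} .
\]
\end{enumerate}
\end{theorem}

The bound in (\emph{iii}) does not involve the regularity of $p_0$. It controls the last term of \eqref{vweak}, which is the only obstruction to passing to the limit in that identity.

\section{Estimates for the stream function}\label{s:stream}

Time plays no role in this section. We fix a smooth $p\in\K$ with $q\ge c$, where $0<c\le1$. We let $\psi$ be the solution of \eqref{ell}, and put $u=J\nabla\psi$.

\begin{lemma}\label{l:energy}
$\displaystyle\int\hat A\nabla\psi\cdot\nabla\psi\le1/c$.
\end{lemma}

\begin{proof}
Call the integral $E$. By \eqref{ell}, the Cauchy-Schwarz inequality and $\hat A^{-1}=A/q$,
\[
E=\int\nabla p\cdot\nabla\psi\le E^{1/2}\Big(\int\frac{A\nabla p\cdot\nabla p}q\Big)^{1/2}.
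\]
By \eqref{basic}, the last integral is at most $\frac1{2c}\int\lambda=\frac1c$.
\end{proof}

\subsection{Partial Legendre coordinates}

Let $(x_1,x_2)$ be \emph{any} positively oriented orthonormal coordinates, not necessarily aligned with the lattice. Define
\[
\Theta(x)=(\pa_1P(x),x_2)=:(\xi,z).
\]
Since $A_{11}>0$ and $|\nabla p|\le1$, this is a diffeomorphism of $\R^2$ with Jacobian $A_{11}$, and $|\Theta(x)-x|\le1$. Write $\Theta^{-1}(\xi,z)=(X(\xi,z),z)$ and $\widetilde g=g\circ\Theta^{-1}$. Then $\pa_1g=A_{11}\widetilde g_\xi$ and $\pa_2g=A_{12}\widetilde g_\xi+\widetilde g_z$. Substituting, we find
\begin{align}
\hat A\nabla g\cdot\nabla h\;dx&=\big(\widetilde q\,\widetilde g_\xi\widetilde h_\xi+\widetilde g_z\widetilde h_z\big)\,d\xi\,dz,\label{pl1}\\
J\nabla g\cdot\nabla\pa_1P\;dx&=-\widetilde g_z\,d\xi\,dz .\label{pl2}
\end{align}
By \eqref{pl1}, the lower bound on $q$ is enough to control the ordinary Dirichlet integral of $\widetilde g$.

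\subsection{Continuity across fronts}

The transform stretches the fronts that are transverse to the first axis. The idea of the next proof is to choose the axes, for each pair of points, so that this pair is not separated.

\begin{proposition}\label{p:mod}
There is an absolute constant $C_0\ge1$ such that, for $0<r\le\frac12$ and $|x^0-x^1|\le r$,
\[
|\psi(x^0)-\psi(x^1)|\le\omega(r):=\frac{C_0}{c\sqrt{\log(1/r)}} .
\]
In particular $\|\psi\|_\infty\le C/c$.
\end{proposition}

\begin{proof}
Choose the first axis orthogonal to $\nabla P(x^1)-\nabla P(x^0)$. Then $\Theta(x^0)$ and $\Theta(x^1)$ have the same first component, so
\begin{equation}\label{close}
|\Theta(x^1)-\Theta(x^0)|\le r .
\end{equation}
For $0<\rho\le1$, let $D_\rho$ be the open disc of radius $\rho$ centred at $\Theta(x^0)$, and let $\Omega_\rho=\Theta^{-1}(D_\rho)$. On $\Omega_\rho$ we have
\[
|\pa_1P(x)-\pa_1P(x^0)|\le\rho,\quad|x_2-x_2^0|\le\rho,\quad|x_1-x_1^0|\le3,\quad|\pa_2P(x)-\pa_2P(x^0)|\le3 .
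\]
In particular $\Omega_\rho\subset B_4(x^0)$. Define
\[
g(x)=\psi(x)-\tfrac12|x-x^0|^2,\qquad h(x)=P(x)-P(x^0)-\nabla P(x^0)\cdot(x-x^0).
\]
By convexity,
\[
0\le h(x)\le(\nabla P(x)-\nabla P(x^0))\cdot(x-x^0)\le6\rho\qquad\text{on }\Omega_\rho .
\]
Also $Lg=\Delta p-\lambda=-2$ and $Lh=2q$, so $Lg\le0\le L(g+h/c)$. We apply the minimum principle to $g$ and the maximum principle to $g+h/c$, and obtain
\begin{equation}\label{oscin}
\osc_{\Omega_\rho}g\le\osc_{\pa D_\rho}\widetilde g+\frac{6\rho}c .
\end{equation}

By \eqref{pl1}, Lemma \ref{l:energy}, \eqref{basic} and periodicity,
\[
\int_{D_1}|\nabla\widetilde g|^2\le\frac1c\int_{B_4(x^0)}\hat A\nabla g\cdot\nabla g\le\frac2c\int_{B_4(x^0)}\big(\hat A\nabla\psi\cdot\nabla\psi+16\lambda\big)\le\frac C{c^2}.
\]
On each circle, $(\osc_{\pa D_\rho}\widetilde g)^2\le2\pi\rho\int_{\pa D_\rho}|\nabla\widetilde g|^2$. Dividing by $\rho$ and integrating over $(r,\sqrt r)$, we find a radius $\rho$ in this interval for which
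\[
\Big(\osc_{\pa D_\rho}\widetilde g\Big)^2\le\frac C{c^2\log(1/r)} .
\]
By \eqref{close}, both $x^0$ and $x^1$ lie in $\Omega_\rho$. Hence \eqref{oscin} gives
\[
|\psi(x^1)-\psi(x^0)|\le\frac{r^2}2+\frac C{c\sqrt{\log(1/r)}}+\frac{6\sqrt r}c\le\omega(r),
\]
if $C_0$ is large enough. The last assertion follows because $\psi$ has mean zero.
\end{proof}

\subsection{The energy flux to small scales}

We now use the standard axes, so that $\Theta$ induces a diffeomorphism of $\T^2$. For $0<\eta\le\frac12$, let $K$ denote convolution \emph{in the variable $x_1$ only} with $k_\eta=\eta^{-1}k(\cdot/\eta)$. Here $k$ is a fixed smooth even probability density supported in $[-1,1]$. Put
\[
\Pi_\eta=\int(\pa_1p-K\pa_1p)\;u\cdot\nabla\pa_1P\,dx .
\]

\begin{proposition}\label{p:flux}
$|\Pi_\eta|\le4\sqrt{\omega(\eta)}$.
\end{proposition}

\begin{proof}
Write $\omega=\omega(\eta)$, and define on $\T^3$
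\[
g(\xi,\xi',z)=\tp(\xi,z)-\tp(\xi',z).
\]

\emph{Step 1: the flux involves only the set where $g$ is small.} Since $k$ is even, $\pa_1p-K\pa_1p=\pa_1P-K\pa_1P$. By \eqref{pl2},
\[
\Pi_\eta=-\int_{\T^2}\ell\,\tp_z\,d\xi\,dz,\qquad\ell(\xi,z)=\xi-(K\pa_1P)(X(\xi,z),z).
\]
Fix $z$ and omit it from the notation. The function $X$ is increasing, with inverse $\pa_1P$. So, for every $s$,
\[
\xi-\pa_1P(X(\xi)-s)=\int_\R\big(\mathbf 1_{\{\xi'<\xi\}}-\mathbf 1_{\{s<X(\xi)-X(\xi')\}}\big)\,d\xi' .
\]
Integrating against $k_\eta(s)\,ds$ gives $\ell(\xi)=\int_\R m(\xi,\xi')\,d\xi'$, where
\[
m(\xi,\xi')=\mathbf 1_{\{\xi'<\xi\}}-H\big(X(\xi)-X(\xi')\big),\qquad H(\sigma)=\int_{-\infty}^\sigma k_\eta .
\]
Since $H(\sigma)+H(-\sigma)=1$, the kernel $m$ is antisymmetric off the diagonal. It satisfies $|m|\le\frac12$ and $m(\xi+1,\xi'+1)=m(\xi,\xi')$. It vanishes when $|X(\xi)-X(\xi')|\ge\eta$. As $|X(\xi)-\xi|\le\frac12$, this includes the case $|\xi-\xi'|\ge2$.

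Therefore $\bar m(\xi,\xi',z)=\sum_{j\in\mathbb Z}m(\xi,\xi'+j,z)$ defines a function on $\T^3$ that is a.e.\ antisymmetric in $(\xi,\xi')$, with $|\bar m|\le2$. Wherever $\bar m\ne0$, Proposition \ref{p:mod} and the periodicity of $\tp$ give $|g|\le\omega$. Consequently
\[
\Pi_\eta=-\int_{\T^3}\bar m\,\tp_z(\xi,z)=-\frac12\int_{\T^3}\bar m\,g_z,
\qquad\text{so}\qquad
|\Pi_\eta|\le\Big(\int_{\{|g|\le\omega\}}g_z^2\Big)^{1/2}.
\]

\emph{Step 2: doubling of variables.} By \eqref{ell}, \eqref{pl1} and \eqref{basic}, every smooth function $\phi$ on $\T^2$ satisfies
\[
\int_{\T^2}\big(\widetilde q\,\tp_\xi\phi_\xi+\tp_z\phi_z\big)\,d\xi\,dz=-\int(\phi\circ\Theta)\,\Delta p\,dx\le4\|\phi\|_\infty .
\]
Let $G$ be smooth, odd and nondecreasing, with $G'=1$ on $[-\omega,\omega]$ and $|G|\le2\omega$. For fixed $\xi'$, take $\phi=G(g(\cdot,\xi',\cdot))$. The first term of the integrand is then $\widetilde q\,G'(g)\tp_\xi^2\ge0$. Dropping it and integrating in $\xi'$, we get
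\[
\int_{\T^3}G'(g)\,\tp_z(\xi,z)\,g_z\le8\omega .
\]
Exchanging $\xi$ and $\xi'$ changes the sign of $g$, and $G'$ is even. Hence also
\[
-\int_{\T^3}G'(g)\,\tp_z(\xi',z)\,g_z\le8\omega .
\]
The sum of these inequalities is $\int_{\T^3}G'(g)g_z^2\le16\omega$. Together with Step 1, this proves the claim.
\end{proof}

\subsection{Integrability of the velocity}

\begin{lemma}\label{l:bern}
For $2<m<\infty$ we have $\|u\|_m\le C_mc^{-1}\|\lambda\|_m^2$.
\end{lemma}

\begin{proof}
Let $S=D^2\psi$. The identity $(\tr N)^2=\tr(N^2)+2\det N$, applied to $N=\hat AS$, gives
\[
(\Delta p)^2=|\hat A^{1/2}S\hat A^{1/2}|^2+2q\det S\ge\frac{q^2}{\lambda^2}|S|^2+2q\det S,
\]
because the eigenvalues of $\hat A$ are at least $q/\lambda$. We divide by $q$ and integrate. Since $\int\det S=0$ and $\Delta p=\lambda-\int\lambda$, we obtain
\[
\|S/\lambda\|_2\le c^{-1}\|\Delta p\|_2\le c^{-1}\|\lambda\|_m .
\]
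Define $r$ by $\frac1r=\frac12+\frac1m$. The Sobolev and H\"older inequalities give $\|u\|_m\le C_m\|S\|_r\le C_m\|S/\lambda\|_2\|\lambda\|_m$.
\end{proof}

\section{Global regularity of the viscous system}\label{s:reg}

In this section we prove the existence statement and parts (\emph{i}) and (\emph{ii}) of Theorem \ref{viscous}.

\begin{lemma}\label{l:local}
There is a unique smooth solution of \eqref{vsg}, with $\int p=0$ and $A>0$, on a maximal interval $[0,T_*)$. If $T_*<\infty$, then $\|p\|_{C^{2,1/4}}+\|A^{-1}\|_\infty$ is unbounded on $[0,T_*)$.
\end{lemma}

\begin{proof}
For $p$ with $A>0$, solve \eqref{ell} and put $u=J\nabla\psi$ and $f[p]=-\Delta^{-1}\nabla\cdot(Au)$. The field $J\nabla p-Au$ has zero curl and zero mean, so it equals $\nabla f[p]$. Thus \eqref{vsg} is equivalent to
\[
\pa_tp=\kappa\Delta p+f[p].
\]
By Schauder theory, for $k\ge2$ the map $p\mapsto f[p]$ is smooth from the open set $\{A>0\}\subset C^{k,\beta}$ to $C^{k-1,\beta}$. It is Lipschitz on bounded convex sets on which $A$ is bounded below.

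The operator $e^{\tau\Delta}$ maps $C^{1,1/4}$ to $C^{2,1/4}$ with norm at most $C(1+\tau^{-1/2})$, and it preserves lower bounds on $A$. Hence Duhamel's formula defines a contraction on a small ball about $e^{\kappa t\Delta}p_0$ in $C([0,T_0];C^{2,1/4})$. The time $T_0$ depends only on $\kappa$, $\|p_0\|_{C^{2,1/4}}$ and $\|A(0)^{-1}\|_\infty$. Repeated use of \eqref{heat2} gives smoothness in $x$, and the equation then gives smoothness in $t$.
\end{proof}

\begin{lemma}\label{l:pv}
On $[0,T_*)$ we have $q\ge c$.
\end{lemma}

\begin{proof}
Differentiating \eqref{vsg} gives
\[
(\pa_t+u\cdot\nabla)A+A\,Du=J(A-I)+\kappa\Delta A .
\]
Multiply by $A^{-1}$ and take the trace. The terms $\tr Du$, $\tr(A^{-1}JA)$ and $\tr(A^{-1}J)$ vanish. Moreover
\[
\tr(A^{-1}\Delta A)=\Delta\log q+\sum_k|A^{-1/2}\pa_kA\,A^{-1/2}|^2 .
\]
Hence $(\pa_t+u\cdot\nabla-\kappa\Delta)\log q\ge0$, and the minimum principle applies.
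\end{proof}

\begin{remark}
Here it matters that both components of $\theta$ diffuse at the same rate. When the rates differ, diffusion can destabilise a balanced flow with positive potential vorticity \cite{mcintyre}.
\end{remark}

\begin{proof}[Proof of Theorem \ref{viscous}: existence, (i) and (ii)]
Fix $T$, let $T'<\min(T,T_*)$, and put $Q=(0,T')\times\T^2$. Call a quantity \emph{controlled} if it is at most $\Lambda^{C_T}$, with $C_T$ depending only on $T$. Sums and products of controlled quantities are controlled, and so are $1/c$ and $1/\kappa$. By Lemma \ref{l:pv}, the results of Section \ref{s:stream} apply at each time.

\emph{Step 1: $\|D^2p\|_{L^{24}(Q)}$ is controlled.} Let $\chi=\pa_ip$. For $\delta\le\frac12$, let $\psi_\delta=\rho_\delta*\psi$ be the spatial mollification of $\psi$. By Proposition \ref{p:mod},
\[
\|\psi-\psi_\delta\|_\infty\le\omega(\delta),\qquad\|\nabla\psi_\delta\|_\infty\le\frac C{c\delta}.
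\]
For smooth functions $g,h$ we have $J\nabla g\cdot\nabla h=-\nabla\cdot(gJ\nabla h)=\nabla\cdot(hJ\nabla g)$. So the $i$-th component of \eqref{vsg} can be written
\[
\pa_t\chi-\kappa\Delta\chi=\nabla\cdot F,\qquad F=(\psi-\psi_\delta)J\nabla\chi-\chi J\nabla\psi_\delta+(\psi-p)Je_i .
\]
Here $|F|\le\omega(\delta)|\nabla\chi|+C/(c\delta)$. By \eqref{maxreg},
\[
\|\nabla\chi\|_{L^{24}(Q)}\le\frac{C_{24}\,\omega(\delta)}\kappa\|\nabla\chi\|_{L^{24}(Q)}+CT^{1/24}\Big(\frac1{c\kappa\delta}+\|p_0\|_{C^2}\Big),
\]
where we may assume $C_{24}\ge1$. Choose $\delta$ so that $\log(1/\delta)=(2C_0C_{24})^2(c\kappa)^{-2}$. Then $1/\delta$ is controlled, and the first coefficient on the right equals $\frac12$. The norm on the left is finite because $T'<T_*$, so that term can be absorbed.

\emph{Step 2: H\"older continuity of $A$.} By Lemma \ref{l:bern},
\[
\|Au\|_8\le\|\lambda\|_{24}\|u\|_{24}\le Cc^{-1}\|\lambda\|_{24}^3 .
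\]
Hence $\|Au\|_{L^8(Q)}$ is controlled, by Step 1. We now use
\begin{equation}\label{duhamel}
\nabla p(t)=e^{\kappa t\Delta}\nabla p_0+\int_0^te^{\kappa(t-s)\Delta}(J\nabla p-Au)(s)\,ds
\end{equation}
together with \eqref{heat1}. Since $\tau^{-3/4}\in L^{8/7}(0,T)$, the norm $\sup_{t\le T'}\|p\|_{C^{2,1/4}}$ is controlled. So is $\|A^{-1}\|_\infty$, because $|A^{-1}|\le\lambda/c$.

These bounds do not depend on $T'$, and $T$ is arbitrary. Lemma \ref{l:local} therefore gives $T_*=\infty$, and Lemma \ref{l:pv} gives (\emph{i}).

\emph{Step 3: higher derivatives.} Suppose that $\|p\|_{C^{k+2,\beta}}$ is controlled on $[0,T]$. By \eqref{schauder} and Proposition \ref{p:mod}, so is $\|\psi\|_{C^{k+2,\beta}}$, and hence $\|Au\|_{C^{k,\beta}}$. If $k\le1$, then \eqref{duhamel} and \eqref{heat2} show that $\|p\|_{C^{k+3,\beta/2}}$ is controlled. Starting from $k=0$ and $\beta=\frac14$, we conclude that $p$ and $\psi$ are controlled in $C^{4,1/16}$.

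Equation \eqref{vsg} now controls $\|\pa_tp\|_{C^2}$. Finally, differentiating \eqref{ell} in time gives
\[
L\pa_t\psi=\nabla\cdot\big(\nabla\pa_tp-(\pa_t\hat A)\nabla\psi\big).
\]
Testing with $\pa_t\psi$ shows that $\|\pa_tu\|_2$ is controlled. This proves (\emph{ii}).
\end{proof}

\section{Absence of anomalous dissipation}\label{s:diss}

\begin{proof}[Proof of Theorem \ref{viscous} (iii)]
Let $\chi=\pa_1p$, and let $K$ and $\Pi_\eta$ be as in Proposition \ref{p:flux}. The first component of \eqref{vsg} is
\[
\pa_t\chi+u\cdot\nabla\pa_1P=-\pa_2p+\kappa\Delta\chi .
\]
Put $e(t)=\frac12\int\chi(\chi-K\chi)$. Since $K$ is self-adjoint, $e'=\int(\chi-K\chi)\pa_t\chi$, that is,
\begin{equation}\label{balance}
\kappa\|\nabla\chi\|_2^2=-e'-\Pi_\eta-\int(\chi-K\chi)\pa_2p+\kappa\int\nabla\chi\cdot K\nabla\chi .
\end{equation}
By \eqref{basic}, $\|\chi-K\chi\|_1\le\eta\|\pa_1\chi\|_1\le2\eta$. Hence $|e|\le\eta/2$, and the third term on the right of \eqref{balance} is at most $\eta$ in absolute value. For the last term, two integrations by parts give
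\[
\int\nabla\chi\cdot K\nabla\chi=\int\Delta p\;K\pa_1\chi\le\|\Delta p\|_1\|k_\eta'\|_{L^1(\R)}\|\chi\|_\infty\le\frac C\eta .
\]
We integrate \eqref{balance} in time and use Proposition \ref{p:flux}:
\[
\kappa\int_0^T\|\nabla\pa_1p\|_2^2\,dt\le\eta+T\Big(4\sqrt{\omega(\eta)}+\eta+\frac{C\kappa}\eta\Big).
\]
With $\eta=\sqrt\kappa$, the right-hand side is at most $C(1+T)(c^2\log(1/\kappa))^{-1/4}$. Rotation by a right angle preserves the lattice and the system \eqref{vsg}, so the same bound holds for $\pa_2p$.
\end{proof}

\section{Convergence of the Navier-Stokes solutions}\label{s:conv}

\subsection{The limit of small slope}

We first compare \eqref{ns1}-\eqref{ns2} with \eqref{vsg} at a fixed value of $\kappa$. The functional is that of \cite{BC}. The additional points are the diffusion of $\theta$ and the size of the constants.

\begin{proposition}\label{p:rel}
Let $(p,\bar u)$ and $\Lambda$ be as in Theorem \ref{viscous}. Let $(\theta,u)$ be a smooth solution of \eqref{ns1}-\eqref{ns2} with the same $\kappa$ and with $0<\eps\le1$. Then, for $t\le T$,
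\[
\|\theta(t)-\nabla p(t)\|_2+\eps\|u(t)\|_2\le\exp(\Lambda^{C_T})\big(\|\theta(0)-\nabla p_0\|_2+\eps\|u(0)\|_2+\eps\big),
\]
where $C_T$ depends only on $T$.
\end{proposition}

\begin{proof}
Let $R$ denote a bound of the form $\Lambda^{C_T}$, which may increase from line to line. Put
\[
Y=x+\theta,\qquad\sigma=\theta-\nabla p,\qquad\zeta=\nabla P^*(Y)-x,\qquad v=u-\bar u,
\]
and
\[
B=P(x)+P^*(Y)-x\cdot Y .
\]
The functions $\sigma$, $\zeta$ and $B$ are periodic in $x$, and
\begin{equation}\label{sz}
\sigma=\nabla P(x+\zeta)-\nabla P(x).
\end{equation}
By Theorem \ref{viscous} (\emph{ii}), the quantities $B$, $|\sigma|^2$ and $|\zeta|^2$ are comparable up to a factor $R$, and $|\sigma-A\zeta|\le R|\zeta|^2$.

We have $(\pa_t+u\cdot\nabla)Y=J\theta+\kappa\Delta\theta$ and $(\pa_tP^*)(Y)=-(\pa_tp)(x+\zeta)$. The chain rule therefore gives
\[
\frac d{dt}\int B=\int\big[\pa_tp(x)-\pa_tp(x+\zeta)\big]-\int\sigma\cdot u+\int\zeta\cdot(J\theta+\kappa\Delta\theta).
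\]
By Taylor's formula and \eqref{vsg}, the expression in square brackets is at most
\[
-\zeta\cdot(J\nabla p+\kappa\Delta\nabla p-A\bar u)+R|\zeta|^2 .
\]
Replacing $A\zeta$ by $\sigma$ in the term $A\zeta\cdot\bar u$, and using $|\zeta\cdot J\sigma|\le R|\zeta|^2$, we obtain
\[
\frac d{dt}\int B\le-\int\sigma\cdot v-\kappa\sum_k\int\pa_k\zeta\cdot\pa_k\sigma+R\int|\zeta|^2 .
\]
By \eqref{sz}, $\pa_k\sigma=A(x+\zeta)\pa_k\zeta+(A(x+\zeta)-A(x))e_k$. Hence
\[
-\pa_k\zeta\cdot\pa_k\sigma\le-R^{-1}|\pa_k\zeta|^2+R|\zeta||\pa_k\zeta|\le R^3|\zeta|^2 .
\]
It follows that
\begin{equation}\label{pot}
\frac d{dt}\int B\le-\int\sigma\cdot v+R\int B .
\end{equation}

Next, \eqref{ns2} can be written
\[
\eps^2\big(\pa_tv+u\cdot\nabla v+Jv-\kappa\Delta v+v\cdot\nabla\bar u+\bar r\big)+\nabla(\pi-p)=\sigma,
\]
where $\bar r=\pa_t\bar u+\bar u\cdot\nabla\bar u+J\bar u-\kappa\Delta\bar u$ satisfies $\|\bar r\|_2\le R$. Testing with $v$ gives
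\begin{equation}\label{kin}
\frac{\eps^2}2\frac d{dt}\|v\|_2^2\le\int\sigma\cdot v+R\eps^2\big(\|v\|_2^2+1\big).
\end{equation}
The terms $\int\sigma\cdot v$ cancel when \eqref{pot} and \eqref{kin} are added. Thus $\mathcal E=\int B+\frac12\eps^2\|v\|_2^2$ satisfies $\mathcal E'\le R(\mathcal E+\eps^2)$. Gronwall's lemma and the bound $\|\bar u\|_2\le R$ complete the proof.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

For large $n$, let $p^n$ be the solution given by Theorem \ref{viscous} with datum $p_0^n$ and parameters $\kappa_n,c_n$. Let $\nu^n_t$ be its potential density.

\emph{Step 1: $\theta_n$ is close to $\nabla p^n$.} By \eqref{d2}, for large $n$,
\[
(c_n\kappa_n)^{-2}\le\kappa_n^{-2}\log(1/\kappa_n)\le\kappa_n^{-3}.
\]
Hence $\Lambda_n\le(1+M)\exp(\kappa_n^{-3})$ by \eqref{d1}. For fixed $T$ and large $n$, \eqref{regime} then gives
\[
\exp(\Lambda_n^{C_T})\le\exp\big(\exp(2C_T\kappa_n^{-3})\big)\le\exp\sqrt{\log(1/\eps_n)}\le\eps_n^{-\gamma/2}.
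\]
By Proposition \ref{p:rel} and \eqref{d3},
\begin{equation}\label{near}
\sup_{t\le T}\big(\|\theta_n-\nabla p^n\|_2+\eps_n\|u_n\|_2\big)\le(M+1)\,\eps_n^{\gamma/2}\to0 .
\end{equation}

\emph{Step 2: compactness.} By Theorem \ref{viscous} (\emph{iii}) and \eqref{d2}, for every $T$,
\begin{equation}\label{Dn}
D_n(T):=\kappa_n\int_0^T\|I+D^2p^n\|_2^2\,dt=2\kappa_nT+\kappa_n\int_0^T\|D^2p^n\|_2^2\,dt\to0 .
\end{equation}
Weak convergence of probability measures on $\T^2$ is metrised by
\[
\mathrm d(\nu,\nu')=\sup\Big\{\int\varphi\,d(\nu-\nu'):\ \|\varphi\|_{C^2}\le1\Big\}.
\]
By \eqref{vweak},
\[
\mathrm d(\nu_t^n,\nu_s^n)\le C|t-s|+CD_n(T)\qquad\text{for }s,t\le T .
\]
From any subsequence, extract a further one along which $\nu^n_t$ converges at every rational time. By the last inequality and \eqref{Dn}, it converges uniformly on every $[0,T]$ to a Lipschitz curve $\nu_t$.

The map $p\mapsto\nabla P\#dx$ is continuous on the compact set $\K$, and it is injective by Theorem \ref{t:ot}. So its image is compact and its inverse is uniformly continuous. It follows that $\nu_t$ is the potential density of a curve $p\in C([0,\infty);\K)$, and that
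\[
p^n\to p\qquad\text{in }C([0,T];H^1(\T^2))\text{ for every }T .
\]
By \eqref{d1}, the initial value of $p$ is $p_0$.

\emph{Step 3: the limit equation.} Integrate \eqref{vweak} in time. The last term tends to zero by \eqref{Dn}, and the others converge because $\nabla p^n$ converges strongly. Thus $p$ is a stable weak solution. Together with \eqref{near}, this proves (\emph{i}).

By \eqref{venergy} and \eqref{Dn}, $\|\nabla p_t\|_2$ is constant. By (\emph{i}), the Navier-Stokes energies at times $0$ and $T$ then have the same limit. So \eqref{nsenergy} yields (\emph{ii}).

\emph{Step 4: the Lagrangian flow.} Suppose that $c_n\ge c>0$. By Theorem \ref{viscous} (\emph{i}), $\nu^n_t\le1/c$, and hence $\nu_t\le1/c$. Therefore $\nabla P_t^*$ and $\nabla P_t$ are inverse to each other, $dx$-a.e.\ and $\nu_t$-a.e.\ respectively, and $\nu$ solves \eqref{dual}.

The function $P_t^*$ is convex and $P^*_t-\frac12|y|^2$ is periodic. So $w$ is divergence free, and by \eqref{basic} it is bounded in $L^\infty\cap BV$ uniformly in time. By Theorem \ref{t:amb}, $\nu_t=\Phi_t\#\nu_0=\nu_0\circ\Phi_t^{-1}$, which is a rearrangement of $\nu_0$. Following \cite{CF,CGP}, define
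\[
F_t=\nabla P_t^*\circ\Phi_t\circ\nabla P_0 .
\]
Then $F_0=\mathrm{id}$ a.e., and $F_t\#dx=\nabla P_t^*\#\nu_t=dx$. For each $t$ we have $Z_t=\Phi_t\circ\nabla P_0$ a.e. Since $\nu_0$ is absolutely continuous, $t\mapsto\Phi_t(\nabla P_0(x))$ is an integral curve of $w$ for a.e.\ $x$. Hence $\pa_tZ=w(t,Z)=J(Z-F)$, which proves (\emph{iii}). \qed

\section{Conclusion}

Theorem \ref{main} shows that stable weak solutions of the semi-geostrophic system describe a singular limit of the Navier-Stokes equations for all time, from any stable initial state, with or without fronts. The stability principle is assumed only at the initial time. At later times it follows from the minimum principle for the potential vorticity. Fronts dissipate no energy in the limit and, under a uniform positive lower bound on the initial potential vorticity, they create no potential vorticity. The proof also gives global regularity for the viscous semi-geostrophic system, Theorem \ref{viscous}.

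The result has definite limits. It concerns periodic Boussinesq slices at unit Prandtl number. It does not cover the compressible system of \cite{CGP}, nor rigid boundaries, which are present in the computations of \cite{NH,VCC}. The viscosity must vanish slowly, as in \eqref{regime}, and we do not know whether this condition can be removed. Finally, we do not prove that the limit is independent of the subsequence.

\begin{thebibliography}{99}\small

\bibitem{ambrosio} L. Ambrosio, Transport equation and Cauchy problem for BV vector fields. \emph{Invent. Math.} 158 (2004), 227--260.

\bibitem{ACDF} L. Ambrosio, M. Colombo, G. De Philippis and A. Figalli, Existence of Eulerian solutions to the semigeostrophic equations in physical space: the 2-dimensional periodic case. \emph{Comm. Partial Differential Equations} 37 (2012), 2209--2227.

\bibitem{ACDF3} L. Ambrosio, M. Colombo, G. De Philippis and A. Figalli, A global existence result for the semigeostrophic equations in three dimensional convex domains. \emph{Discrete Contin. Dyn. Syst.} 34 (2014), 1251--1268.

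\bibitem{AG} L. Ambrosio and W. Gangbo, Hamiltonian ODEs in the Wasserstein space of probability measures. \emph{Comm. Pure Appl. Math.} 61 (2008), 18--53.

\bibitem{BB} J.-D. Benamou and Y. Brenier, Weak existence for the semigeostrophic equations formulated as a coupled Monge-Amp\`ere/transport problem. \emph{SIAM J. Appl. Math.} 58 (1998), 1450--1461.

\bibitem{brenier} Y. Brenier, Optimal transport, convection, magnetic relaxation and generalized Boussinesq equations. \emph{J. Nonlinear Sci.} 19 (2009), 547--570.

\bibitem{BC} Y. Brenier and M. Cullen, Rigorous derivation of the $x$-$z$ semigeostrophic equations. \emph{Commun. Math. Sci.} 7 (2009), 779--784.

\bibitem{CG} L. Caffarelli and C. Guti\'errez, Properties of the solutions of the linearized Monge-Amp\`ere equation. \emph{Amer. J. Math.} 119 (1997), 423--465.

\bibitem{CMal} G. Carlier and H. Malamut, Well-posedness and convergence of entropic approximation of semi-geostrophic equations. arXiv:2404.17387.

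\bibitem{CET} P. Constantin, W. E and E. Titi, Onsager's conjecture on the energy conservation for solutions of Euler's equation. \emph{Comm. Math. Phys.} 165 (1994), 207--209.

\bibitem{cordero} D. Cordero-Erausquin, Sur le transport de mesures p\'eriodiques. \emph{C. R. Acad. Sci. Paris S\'er. I} 329 (1999), 199--202.

\bibitem{cui} G. Cui, C. Gu, N. Q. Le, L. Wang and B. Zhou, Global H\"older estimates for linearized Monge-Amp\`ere equations in divergence form with applications to dual semigeostrophic equations and periodic homogenization. arXiv:2610.02071.

\bibitem{CF} M. Cullen and M. Feldman, Lagrangian solutions of semigeostrophic equations in physical space. \emph{SIAM J. Math. Anal.} 37 (2006), 1371--1395.

\bibitem{CGP} M. J. P. Cullen, D. K. Gilbert and B. Pelloni, Solutions of the fully compressible semi-geostrophic system. arXiv:1112.3553.

\bibitem{CM} M. Cullen and H. Maroofi, The fully compressible semi-geostrophic system from meteorology. \emph{Arch. Ration. Mech. Anal.} 167 (2003), 309--336.

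\bibitem{CP} M. J. P. Cullen and R. J. Purser, An extended Lagrangian theory of semi-geostrophic frontogenesis. \emph{J. Atmos. Sci.} 41 (1984), 1477--1497.

\bibitem{egan} C. P. Egan, D. P. Bourne, C. J. Cotter, M. J. P. Cullen, B. Pelloni, S. M. Roper and M. Wilkinson, A new implementation of the geometric method for solving the Eady slice equations. arXiv:2203.04903.

\bibitem{FT} M. Feldman and A. Tudorascu, On the semi-geostrophic system in physical space with general initial data. \emph{Arch. Ration. Mech. Anal.} 218 (2015), 527--551.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}. Springer, 2001.

\bibitem{hoskins} B. J. Hoskins, The geostrophic momentum approximation and the semi-geostrophic equations. \emph{J. Atmos. Sci.} 32 (1975), 233--242.

\bibitem{HB} B. J. Hoskins and F. P. Bretherton, Atmospheric frontogenesis models: mathematical formulation and solution. \emph{J. Atmos. Sci.} 29 (1972), 11--37.

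\bibitem{kruzhkov} S. N. Kruzhkov, First order quasilinear equations in several independent variables. \emph{Math. USSR Sb.} 10 (1970), 217--243.

\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov and N. N. Ural'tseva, \emph{Linear and Quasilinear Equations of Parabolic Type}. American Mathematical Society, 1968.

\bibitem{le} N. Q. Le, H\"older regularity of the 2D dual semigeostrophic equations via analysis of linearized Monge-Amp\`ere equations. \emph{Comm. Math. Phys.} 360 (2018), 271--305.

\bibitem{loeper} G. Loeper, A fully nonlinear version of the incompressible Euler equations: the semigeostrophic system. \emph{SIAM J. Math. Anal.} 38 (2006), 795--823.

\bibitem{mccann} R. J. McCann, A convexity principle for interacting gases. \emph{Adv. Math.} 128 (1997), 153--179.

\bibitem{mcintyre} M. E. McIntyre, Diffusive destabilisation of the baroclinic circular vortex. \emph{Geophys. Fluid Dyn.} 1 (1970), 19--57.

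\bibitem{NH} N. Nakamura and I. M. Held, Nonlinear equilibration of two-dimensional Eady waves. \emph{J. Atmos. Sci.} 46 (1989), 3055--3064.

\bibitem{osada} H. Osada, Diffusion processes with generators of generalized divergence form. \emph{J. Math. Kyoto Univ.} 27 (1987), 597--619.

\bibitem{VCC} A. R. Visram, C. J. Cotter and M. J. P. Cullen, A framework for evaluating model error using asymptotic convergence in the Eady model. \emph{Q. J. R. Meteorol. Soc.} 140 (2014), 1629--1639.

\bibitem{wang} L. Wang, Interior H\"older regularity of the linearized Monge-Amp\`ere equation. arXiv:2405.13297.

\bibitem{WZ} L. Wang and B. Zhou, Interior $C^{1,\alpha}$ estimates for the linearized Monge-Amp\`ere equation in two dimensions. arXiv:2608.22180.

\end{thebibliography}

\end{document}
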